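\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\vol}{{\rm vol}}
\newcommand{\area}{{\rm area}}
\begin{document}

\noindent
{\LARGE\bf The Densest Translative Packings of Tetrahedra

\medskip
\noindent
and Cuboctahedra}

\vspace{0.6cm}
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} Hilbert's 18th problem asks, among other things, how densely space can be packed with tetrahedra in prescribed position. Groemer found a lattice packing of density $18/49=0.3673469\cdots$ in 1962, and Zong conjectured that no translative packing is denser. The best upper bound so far, due to Dostert, Guzm\'an, de Oliveira Filho and Vallentin, is $0.3745683\cdots$. We prove the conjecture: the translative packing densities of a tetrahedron $T$ and a cuboctahedron $C$ are
$$\delta^t(T)=\frac{18}{49}\qquad {\rm and}\qquad \delta^t(C)=\frac{45}{49}.$$
We also show that, up to symmetry, Groemer's packing is the only optimal periodic one. The proof compares the overlaps of the cubes circumscribed about the cuboctahedra with the gaps between these cubes. It does not use a computer.

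\vspace{0.9cm}\noindent
{\large\bf 1. Introduction}

\vspace{0.4cm}\noindent
The last part of Hilbert's 18th problem \cite{hilbert} concerns the densest arrangements of equal solids in space. It names two examples, the sphere and the regular tetrahedron, and it mentions the variant in which the solids are kept in a prescribed position. The sphere was settled by Hales with Ferguson \cite{hales}. The history of the tetrahedron, which begins with Aristotle, is told by Lagarias and Zong \cite{lazo}.

For a convex body $K$ in $\mathbb{E}^3$, write $\delta^l(K)$, $\delta^t(K)$ and $\delta^c(K)$ for the largest densities of its lattice packings, translative packings and congruent packings. Then
$$\delta^l(K)\le \delta^t(K)\le \delta^c(K),$$
and the first two numbers are affine invariants. Throughout, $T$ is a regular tetrahedron and $C$ is a regular cuboctahedron. For congruent packings the known bounds are far apart:
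$$\frac{4000}{4671}\le \delta^c(T)\le 1-2.6\times 10^{-25},$$
by Chen, Engel and Glotzer \cite{ceg} and by Gravel, Elser and Kallus \cite{gek}. Our subject is $\delta^t(T)$.

Minkowski \cite{mink} observed that $K+X$ is a packing exactly when $\frac12 D(K)+X$ is one, where $D(K)=K-K$ is the difference body. Since $D(T)$ is a cuboctahedron whose volume is $20\,\vol(T)$, this gives
$$\delta^t(T)=\frac25\,\delta^t(C).\eqno (1.1)$$
In 1962 Groemer \cite{groemer} constructed a lattice packing of tetrahedra with density $18/49$. In 1970 Hoylman \cite{hoylman} proved that no lattice does better, so that
$$\delta^l(T)=\frac{18}{49}\qquad {\rm and}\qquad \delta^l(C)=\frac{45}{49},\eqno (1.2)$$
and that the optimal lattice is essentially unique. Betke and Henk \cite{bh} later confirmed (1.2) by an algorithm.

The first improvement on the bound $\delta^t(T)\le 2/5$, which is immediate from (1.1), was obtained by Zong \cite{zong14}. He estimated the empty shadow that each cuboctahedron casts in a coordinate direction and proved
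$$\delta^t(T)\le 0.3840610\cdots\qquad {\rm and}\qquad \delta^t(C)\le 0.9601527\cdots .\eqno (1.3)$$
Dostert, Guzm\'an, de Oliveira Filho and Vallentin \cite{dgov} then applied the linear programming bound of Cohn and Elkies \cite{ce}. By a rigorous computer calculation they reached
$$\delta^t(T)\le 0.3745683\cdots\qquad {\rm and}\qquad \delta^t(C)\le 0.9364207\cdots .\eqno (1.4)$$
To our knowledge these are the best bounds in the literature. Zong conjectured in \cite{zong14} that the values in (1.2) are also the translative packing densities, and in \cite{zong18} he proposed a computer program, based on Voronoi cells, to attack this conjecture.

\medskip
We prove the conjecture. A translative packing is called periodic if its set of translation vectors is a finite union of cosets of a three-dimensional lattice.

\medskip\noindent
{\bf The Main Theorem.}
$$\delta^t(C)=\frac{45}{49}\qquad {\it and}\qquad \delta^t(T)=\frac{18}{49}.$$
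{\it Every periodic translative packing of $C$ or of $T$ with this density is a translate of a lattice packing. Its lattice is Groemer's, up to a symmetry of the difference body.}

\medskip
Together with (1.2) and affine invariance, this yields the following.

\medskip\noindent
{\bf Corollary 1.1.} {\it If $K$ is any tetrahedron, or any affine image of the regular cuboctahedron, then $\delta^t(K)=\delta^l(K)$.}

\medskip
In the proof, each cuboctahedron is replaced by its circumscribed cube. These cubes may overlap, but only in small boxes at their vertices, and the density is determined by the volumes of the overlaps and of the gaps (Section 2). Two overlaps at the ends of one edge of a cube force a gap of a definite size (Section 3). Finally, the volume of each overlap is distributed over the three edges at its vertex in such a way that any excess on an edge is paid for by the gap of that edge (Section 4).

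\medskip\noindent
{\bf Remark 1.1.} {\it The idea of measuring empty space along lines parallel to the axes, and of averaging over the three axes, comes from Zong \cite{zong14}, who traces its planar form to L. Fejes T\'oth. Our Lemma $2.2$\,{\rm (iii)} is a relative of Lemma $2.4$ of \cite{zong14}. Redistributing local contributions is the familiar discharging method; in packing theory it appears, for instance, in \cite{hales}. Our proof does not depend on $(1.2)$, $(1.3)$ or $(1.4)$.}

\vspace{0.9cm}\noindent
{\large\bf 2. Method and Terminology}

\vspace{0.4cm}\noindent
We write $x^+=\max\{x,0\}$. A convenient normalization is
$$W=\{{\bf x}:\ \|{\bf x}\|_\infty<3\},\qquad C=\{{\bf x}:\ \|{\bf x}\|_\infty\le 3,\ \|{\bf x}\|_1\le 6\},$$
$$T={\rm conv}\{(3,3,3),\ (3,-3,-3),\ (-3,3,-3),\ (-3,-3,3)\}.$$
The cube $W$ is open. We have $\vol(W)=216$, $\vol(C)=180$, $\vol(T)=72$ and $D(T)=D(C)=2C$. Hence $T+X$ is a packing if and only if $C+X$ is a packing, and this happens if and only if any two distinct points of $X$ satisfy
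$$\|{\bf x}-{\bf y}\|_\infty\ge 6\qquad {\rm or}\qquad \|{\bf x}-{\bf y}\|_1\ge 12.\eqno (2.1)$$
We call such a set $X$ {\it admissible}.

\medskip\noindent
{\bf Example 2.1} (Groemer's lattice){\bf .} {\it Let $\Lambda$ be generated by
$${\bf a}_1=(6,-1,-1),\qquad {\bf a}_2=(-1,6,-1),\qquad {\bf a}_3=(-1,-1,6).$$
Then $\Lambda$ is admissible and $\det\Lambda=196$. So $C+\Lambda$ and $T+\Lambda$ have densities $45/49$ and $18/49$.}

\medskip
Indeed, the $j$th coordinate of $\sum n_i{\bf a}_i$ is $7n_j-(n_1+n_2+n_3)$. If all three coordinates lie in $(-6,6)$, the $n_j$ differ by at most one. Up to a sign and a permutation, the vector is then $(4k,4k,4k)$ or $(4k+6,4k-1,4k-1)$ with $k\in\mathbb{Z}$. The only nonzero possibilities are $\pm(4,4,4)$ and $(2,-5,-5)$, and they have $\ell_1$-norm $12$.

\medskip\noindent
{\bf Lemma 2.1.} {\it Suppose that
$$\det\Gamma\ge 196N\eqno (2.2)$$
whenever an admissible set is a union of $N$ distinct cosets of a lattice $\Gamma$. Then $\delta^t(C)=45/49$ and $\delta^t(T)=18/49$.}

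\medskip\noindent
{\bf Proof.} Take an arbitrary admissible set, and keep only its points in a closed axis-parallel cube of edge $\ell$. Adding $(\ell+6)\mathbb{Z}^3$ to these points gives an admissible set. By (2.2) there are at most $(\ell+6)^3/196$ of them. Letting $\ell\to\infty$ bounds the two densities by $180/196$ and $72/196$, and Example 2.1 attains these values. \hfill$\Box$

\medskip
From now on $X$ is an admissible union of $N$ distinct cosets of $\Gamma$. A {\it cube} means one of the open cubes $W+{\bf x}$ with ${\bf x}\in X$. Two cubes {\it overlap} if they have a common point.

\medskip\noindent
{\bf Lemma 2.2.} {\rm (i)} {\it If two cubes overlap, their intersection is a box whose side lengths satisfy $a+b+c\le 6$. Their centers differ in all three coordinates, and each of the two cubes contains exactly one vertex of the other.}

{\rm (ii)} {\it No point lies in three cubes.}

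{\rm (iii)} {\it A vertex of a cube lies in at most one other cube.}

\medskip\noindent
{\bf Proof.} If the cubes centered at ${\bf x}$ and ${\bf y}$ overlap, the box has sides $6-|x_j-y_j|>0$. Their sum is $18-\|{\bf x}-{\bf y}\|_1$, which is at most $6$ by (2.1). So $0<|x_j-y_j|<6$ for every $j$, and (i) follows.

If three cubes had a common point, then in each coordinate their centers would lie in an interval of length less than $6$. The three mutual $\ell_1$-distances would have sum less than $3\cdot 2\cdot 6=36$, although each is at least $12$. This proves (ii). If a vertex of a cube $P$ lay in two other cubes, nearby points of $P$ would contradict (ii). \hfill$\Box$

\medskip
Vertices and edges are always considered together with the cube to which they belong. Thus there are $8N$ vertices and $12N$ edges modulo $\Gamma$, and all sums over vertices or edges are taken modulo $\Gamma$.

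A vertex ${\bf v}$ of a cube $P$ is {\it occupied} if it lies in another cube $Q$. In that case we call $P\cap Q$ the {\it box at} ${\bf v}$ and denote its volume by $\nu({\bf v})$. If ${\bf v}$ is not occupied, we put $\nu({\bf v})=0$. Let $U$ be the volume of the part of a fundamental domain of $\Gamma$ that lies in no cube.

\medskip\noindent
{\bf Lemma 2.3.}
$$\det\Gamma=216N-\frac12\sum_{\bf v}\nu({\bf v})+U.\eqno (2.3)$$

\medskip\noindent
{\bf Proof.} Let $n({\bf x})$ be the number of cubes containing ${\bf x}$. Since $n\le 2$, the indicator function of the uncovered set is $1-n+\frac12n(n-1)$. Over a fundamental domain, $n$ has integral $216N$, and $n(n-1)$ has integral $\sum\nu({\bf v})$ by Lemma 2.2. \hfill$\Box$

\medskip\noindent
{\bf Example 2.2.} {\it For Groemer's lattice, each cube has two boxes of size $2\times2\times2$ and six of size $4\times1\times1$. Hence $\sum\nu({\bf v})=40$ and $U=0$. For the lattice generated by the vectors $(\pm4,\pm4,\pm4)$, all eight boxes have size $2\times2\times2$. Here $\sum\nu({\bf v})=64$, but $U=72$.}

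\medskip
By (2.3), the inequality (2.2) is equivalent to
$$\sum_{\bf v}\nu({\bf v})\le 40N+2U.\eqno (2.4)$$
We prove it edge by edge. Call an edge $E$ {\it full} if both of its ends are occupied. For $i=1,2$, let $c_i$ be the side parallel to $E$ of the box at the $i$th end, let $a_i$ and $b_i$ be its other two sides, and put
$$u_i=\min\{a_i,b_i\},\qquad d=c_1+c_2,\qquad g=6-d.$$
The two boxes are disjoint by Lemma 2.2 (ii), so $g\ge 0$. We define
$$\mu(E)=\min\{u_1,u_2\},\qquad f(E)=\Bigl(\min\Bigl\{u_1+u_2+d-g,\ \frac d2\Bigr\}\Bigr)^+,$$
$$\rho(E)=g\,\mu(E)\,f(E).\eqno (2.5)$$
If $E$ is not full, we put $\rho(E)=0$. The next section shows that $\rho(E)$ is a volume of empty space that can be credited to $E$.

\vspace{0.9cm}\noindent
{\large\bf 3. Overlapping Cubes, An Estimate of the Gaps}

\vspace{0.4cm}\noindent
The aim of this section is the following estimate.

\medskip\noindent
{\bf Theorem 3.1.} {\it For each coordinate axis, the sum of $\rho(E)$ over the edges parallel to that axis is at most $U$. Consequently}
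$$\sum_E\rho(E)\le 3U.$$

\medskip
We take the axis to be vertical, and all projections are to the horizontal plane. Two cubes $Q_1$, $Q_2$ form a {\it facing pair} if their projections overlap and the bottom of $Q_2$ lies above the top of $Q_1$ at a distance $g$ with $0<g<6$. We write $d=6-g$. After a translation and reflections in vertical coordinate planes, we have
$$Q_1=(0,6)\times(0,6)\times(-6,0),\qquad Q_2=(A-6,A)\times(B-6,B)\times(g,g+6)$$
with $0<A,B\le 6$. The two projections intersect in
$$\Omega=(0,A)\times(0,B).$$
We call the vertices $(0,0)$ and $(A,B)$ of $\Omega$ {\it principal}, and the vertices $(A,0)$ and $(0,B)$ {\it secondary}. We also put
$$s=\frac12(A+B-d),\qquad t=\min\{s,A,B\},\qquad m=\max\{s,g\}.$$
Since $A,B\le 6$, we have
$$t\le s\le 2s-t=\max\{s,\ A-d,\ B-d\}\le m.\eqno (3.1)$$

A cube that meets $\Omega\times(0,g)$ is an {\it intruder}, and the intersection of its projection with $\Omega$ is its {\it footprint}. As $g<6$, an intruder overlaps at least one of $Q_1$ and $Q_2$. It is {\it double} if it overlaps both, and {\it single} otherwise. An intruder that overlaps $Q_i$ crosses the plane of the face of $Q_i$ that looks toward the other cube. So Lemma 2.2 (ii) gives
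$$\mbox{\it two intruders that overlap the same $Q_i$ have disjoint footprints.}\eqno (3.2)$$
In particular, the footprint of a double intruder meets no other footprint.

We assign to each intruder $S$ a vertex of $\Omega$, its {\it home}. Let $S$ overlap $Q_i$, where we take $i=1$ if $S$ is double. The first coordinate of the home is $0$ or $A$ according as the center of $S$ has a smaller or a larger first coordinate than the center of $Q_i$. The second coordinate, $0$ or $B$, is chosen in the same way. The home is a vertex of the footprint, so footprints with the same home intersect. By (3.2), a vertex of $\Omega$ is therefore the home either of one double intruder and nothing else, or of at most two single intruders, at most one for each $Q_i$.

A {\it post} of the pair is a cube $P$ having a vertical edge whose lower end lies in $Q_1$ and whose upper end lies in $Q_2$. This edge is unique and full, and its parameters $d$ and $g$ are those of the pair. We write $\mu(P)$ and $f(P)$ for its values of $\mu$ and $f$. Conversely, every full vertical edge with $g>0$ arises in this way from exactly one facing pair.

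A post is a double intruder. Let $a_i$ and $b_i$ be the sides of $P\cap Q_i$ along the first and second axes. The footprint of $P$ has sides
$$a=\min\{a_1,a_2\},\qquad b=\min\{b_1,b_2\},$$
so that $\mu(P)=\min\{a,b\}$. Moreover $|a_1-a_2|=6-A$ and $|b_1-b_2|=6-B$. If $a_j\ge a_i$, where $\{i,j\}=\{1,2\}$, then $A=6-a_j+a_i\ge a_i+b_j+c_j$. The same reasoning applies to $B$. Hence
$$a+b<\min\{A,B\}\qquad {\rm and}\qquad u_1+u_2<\min\{A,B\}.\eqno (3.3)$$
If the home of $P$ is principal, the minima $a$ and $b$ are attained by the same box, and the other box has horizontal sides $a+6-A$ and $b+6-B$, whose sum is less than $6$. If the home is secondary, the two minima are attained by different boxes. Thus
$$\begin{array}{ll}
A+B>6+a+b&\mbox{if the home of $P$ is principal,}\\[2pt]
u_1+u_2\le a+b&\mbox{if the home of $P$ is secondary.}
\end{array}\eqno (3.4)$$

For a vertex ${\bf w}$ of $\Omega$, let $R_{\bf w}$ be the smallest open axis-parallel rectangle that contains all footprints with home ${\bf w}$. It is either empty or has ${\bf w}$ as a vertex. The {\it size} of a rectangle is the sum of the lengths of two adjacent sides, and the empty rectangle has size $0$.

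\medskip\noindent
{\bf Lemma 3.1.} {\it Suppose that the pair has a post. Then the size of $R_{\bf w}$ is at most
$$\left\{\begin{array}{ll}
m&\mbox{for every ${\bf w}$,}\\
2s-t&\mbox{if ${\bf w}$ is secondary,}\\
t&\mbox{if ${\bf w}$ is the home of a post.}
\end{array}\right.$$
In the last case $R_{\bf w}$ is the footprint of the post, and it is disjoint from the rectangles at the two adjacent vertices.}

\medskip\noindent
{\bf Proof.} Let $S$ be a double intruder whose footprint has sides $\xi$ and $\eta$. An interval of length $6$ that meets $(0,A)$ in length $\xi>0$ meets $(0,6)$ and $(A-6,A)$ in lengths whose sum is $2\xi+6-A$. This is immediate in each of its three possible positions: to the left of both intervals, between them, or to the right of both. The heights of the boxes $S\cap Q_1$ and $S\cap Q_2$ have sum $d$. Adding the inequalities of Lemma 2.2 (i) for these two boxes, we get
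$$(2\xi+6-A)+(2\eta+6-B)+d\le 12,$$
that is, $\xi+\eta\le s$. For a post, (3.3) improves this to $a+b\le t$; in particular $t>0$. By (3.1), the bounds of the lemma hold at the home of a double intruder, and also when $R_{\bf w}$ is empty. If a post has home $(0,0)$, say, then by (3.2) each footprint with home $(A,0)$ has width at most $A-a$, and each footprint with home $(0,B)$ has height at most $B-b$. This gives the last assertion.

It remains to consider a vertex ${\bf w}$ that is the home of single intruders. Put $\kappa=0$ if ${\bf w}$ is principal, and $\kappa=6-\max\{A,B\}$ if it is secondary. Let $S$ be one of these intruders, overlapping $Q_i$. It reaches into the slab $0<z<g$ to a depth $\tau\in(0,g]$, so $S\cap Q_i$ has height $6-\tau$. Let $\alpha,\beta\in(0,6)$ be the distances by which its projection extends beyond ${\bf w}$ in the two coordinate directions that point into $\Omega$. Its footprint has sides $\min\{\alpha,A\}$ and $\min\{\beta,B\}$.

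The horizontal sides of $S\cap Q_i$ are at least $\alpha$ and $\beta$. If ${\bf w}$ is secondary, they are either $\alpha+6-A$ and $\beta$, or $\alpha$ and $\beta+6-B$. Therefore Lemma 2.2 (i) gives
$$\alpha+\beta\le\tau-\kappa.\eqno (3.5)$$

Suppose that a second single intruder $S'$, with parameters $\alpha'$, $\beta'$, $\tau'$, has the same home. It enters the slab from the other side. If $\tau+\tau'>g$, then $S$ and $S'$ overlap in a box with sides
$$6-|\alpha-\alpha'|,\qquad 6-|\beta-\beta'|,\qquad \tau+\tau'-g.$$
By (3.5) their sum is at least $12-g>6$, which is impossible. Hence $\tau+\tau'\le g$.

So, with one single intruder or with two, (3.5) shows that $R_{\bf w}$ has size at most $g-\kappa$. This is $g$ at a principal vertex and $\max\{A,B\}-d$ at a secondary one. Now (3.1) completes the proof. \hfill$\Box$

\medskip
Let $F$ be the set of points of $\Omega$ that lie in no footprint.

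\medskip\noindent
{\bf Lemma 3.2.} {\it For every facing pair,
$$\area(F)\ge\sum_P\mu(P)f(P),$$
where $P$ runs over the posts of the pair.}

\medskip\noindent
{\bf Proof.} We may assume that there is a post. Fix $\lambda$ with $0<\lambda<\max_P\mu(P)$, and call a post {\it active} if $\mu(P)>\lambda$. Since some post is active, Lemma 3.1 gives $2\lambda<t\le\min\{A,B\}$. Put
$$\Omega_\lambda=[\lambda,A-\lambda]\times[\lambda,B-\lambda],$$
and let $\ell(\lambda)$ be the length of the part of its boundary that lies in none of the four rectangles $R_{\bf w}$. By Fubini's theorem, $\area(F)\ge\int\ell(\lambda)\,d\lambda$. It therefore suffices to prove
$$\ell(\lambda)\ge\sum_{P\ {\rm active}}f(P).\eqno (3.6)$$

We call $R_{\bf w}\cap\Omega_\lambda$ the {\it trace} at the corresponding vertex of $\Omega_\lambda$. If $\sigma$ is one of the bounds $m$, $2s-t$, $t$ that Lemma 3.1 provides for $R_{\bf w}$, then the trace has size at most $\sigma-2\lambda$. This also holds for an empty trace, because $\sigma\ge t>2\lambda$.

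Given a side of $\Omega_\lambda$, the {\it depth} of a trace at one of its ends is the extent of the trace perpendicular to that side, and is zero for an empty trace. The side is {\it bridged} if one of the two traces at its ends contains the whole side and is at least as deep as the other. We note that
$$\begin{array}{c}
\mbox{\it if a side ends at the vertex of an active post,}\\
\mbox{\it then neither of the traces at its ends contains it.}
\end{array}\eqno (3.7)$$
For a horizontal side this holds because the footprint of the post has width $a<A-b<A-\lambda$ by (3.3), while the rectangle at the other end has width at most $A-a<A-\lambda$ by Lemma 3.1. The other sides are treated in the same way.

\medskip\noindent
{\bf Case 1.} {\it Some side is bridged.} The argument is the same for all four sides, so suppose that it is the top side. The bridging trace has width $A-2\lambda$ and size at most $m-2\lambda$. Hence both upper traces have depth at most $m-A$. By (3.7), every active post belongs to a lower vertex.

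Let $P$ be an active post, at the lower left vertex say, and consider the left side of $\Omega_\lambda$. The trace of $P$ covers a length $b-\lambda$ of it, the two upper traces together cover at most $m-A$, and the lower right trace misses it by (3.7). Since $\lambda<a$, the uncovered part of this side has length at least
$$(B-2\lambda)-(b-\lambda)-(m-A)\ge A+B-m-(a+b).\eqno (3.8)$$
We distinguish three possibilities.

If $s\ge g$, then $m=s$ and $a+b\le s$, so the right side of (3.8) is at least $d$.

If $s<g$ and the home of $P$ is principal, it is at least $6-g=d$ by (3.4).

If $s<g$ and the home of $P$ is secondary, we use $A+B=2s+d\ge 2(a+b)+d$ and (3.4) to see that it is at least $u_1+u_2+d-g$.

In each case the left side of $\Omega_\lambda$ contributes at least $f(P)$ to $\ell(\lambda)$. An active post at the lower right vertex is dealt with by the right side. This proves (3.6) in Case 1.

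\medskip\noindent
{\bf Case 2.} {\it No side is bridged.} The upper right trace can meet the left side only if it contains the top side. It is then less deep than the upper left trace, so it covers nothing on the left side that the latter does not cover. By this observation and its symmetric versions, the covered part of each side is covered by the two traces at its ends. Hence the covered part of the whole boundary has length at most the sum of the sizes of the four traces. The boundary has length $2(A+B)-8\lambda=4s+2d-8\lambda$, so
$$\ell(\lambda)\ge 4s+2d-\sum_{\bf w}\sigma_{\bf w},\eqno (3.9)$$
where $\sigma_{\bf w}$ is any bound for $R_{\bf w}$ from Lemma 3.1.

If $s\ge g$, we take every $\sigma_{\bf w}=m=s$ and get $\ell(\lambda)\ge 2d$. This proves (3.6), since there are at most four posts and $f(P)\le d/2$.

Now let $s<g$, so that $m=g$, and put $e=t+d-g$. For a post with a secondary home, (3.4) and Lemma 3.1 give $u_1+u_2\le t$. For any post, (3.3) gives $u_1+u_2\le\min\{A,B\}\le t+d/2$. Therefore
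$$f(P)\le\left\{\begin{array}{ll}
\bigl(\min\{e,\ d/2\}\bigr)^+&\mbox{if the home is secondary,}\\[2pt]
\bigl(\min\{e+d/2,\ d/2\}\bigr)^+&\mbox{if the home is principal.}
\end{array}\right.\eqno (3.10)$$

\smallskip\noindent
{\bf Subcase 2.1.} {\it Two active posts have principal homes.} In (3.9) we use the bounds $t$, $t$, $2s-t$, $2s-t$. Again $\ell(\lambda)\ge 2d$, which suffices.

\smallskip\noindent
{\bf Subcase 2.2.} {\it Exactly one active post has a principal home.} The bounds $t$, $g$, $2s-t$, $2s-t$ give $\ell(\lambda)\ge d+e$. If $e\le0$, then by (3.10) the right side of (3.6) is at most $(e+d/2)^+\le(d+e)^+$. If $e>0$, it is at most $d/2+2\min\{e,d/2\}\le d+e$.

\smallskip\noindent
{\bf Subcase 2.3.} {\it No active post has a principal home.} Then some active post has a secondary home, and the bounds $g$, $g$, $t$, $2s-t$ give $\ell(\lambda)\ge 2(s+d-g)\ge 2e$. By (3.10) the right side of (3.6) is at most $2e^+$.

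\smallskip
Since $\ell(\lambda)\ge0$, (3.6) holds in all cases, and the lemma follows. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem 3.1.} To each facing pair we attach the prism $F\times(0,g)$, which meets no cube. By Lemma 3.2, its volume is at least the sum of $\rho(E)$ over the vertical edges that arise from the pair.

Prisms of different pairs are disjoint. Indeed, from a point of the prism, move down and up along the vertical line until a cube is reached. This determines the height of the top of $Q_1$ and of the bottom of $Q_2$. By Lemma 2.2 (i), two cubes that meet the same vertical line cannot be at the same height. So the point determines $Q_1$ and $Q_2$.

Summing over the facing pairs modulo $\Gamma$, we see that the vertical edges contribute at most $U$. The other two directions are symmetric. \hfill$\Box$

\vspace{0.9cm}\noindent
{\large\bf 4. Overlapping Cubes, A Distribution of Weights}

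\vspace{0.4cm}\noindent
For $0\le c\le 6$ define
$$H(c)=\left\{\begin{array}{ll}
\frac52&\mbox{if $0\le c\le\frac32$,}\\[3pt]
\frac52-(c-\frac32)^2&\mbox{if $\frac32\le c\le2$,}\\[3pt]
\frac{17}4-c&\mbox{if $2\le c\le4$,}\\[3pt]
(\frac92-c)^2&\mbox{if $4\le c\le\frac92$,}\\[3pt]
0&\mbox{if $\frac92\le c\le6$.}
\end{array}\right.$$
This function is non-increasing and $1$-Lipschitz, and it satisfies
$$H(c)+H(6-c)=\frac52,\qquad H(c)\ge\frac{17}4-c-\bigl((2-c)^+\bigr)^2.\eqno (4.1)$$
For $u>0$ put
$$L(c,u)=\frac23(2c+u)-\frac34,\qquad G(c,u)=\min\{H(c),\ L(c,u)^+\},$$
$$\omega(c,u)=\min\Bigl\{G(c,u),\ \frac32uG(c,u),\ \frac94u\Bigr\}.\eqno (4.2)$$
Thus $0\le\omega\le G\le 5/2$. We shall use that
$$L(c,u)\le c+\frac54\qquad\mbox{whenever } c+2u\le6.\eqno (4.3)$$

Each end of each edge now receives a {\it weight}. If the end is occupied, its weight is $\omega(c,u)$, where $c$ is the side of its box parallel to the edge and $u$ is the smaller of the other two sides. If it is not occupied, its weight is $0$.

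\medskip\noindent
{\bf Example 4.1.} {\it For the boxes that occur in Groemer's lattice, the weights are}
$$\omega(2,2)=\frac94,\qquad \omega(4,1)=\frac14,\qquad \omega(1,1)=\frac54.$$

\medskip\noindent
{\bf Lemma 4.1.} {\it The weights $\omega_1$, $\omega_2$ at the ends of any edge $E$ satisfy}
$$\omega_1+\omega_2\le\frac52+\frac23\rho(E).$$

\medskip\noindent
{\bf Proof.} Put $\Delta=\omega_1+\omega_2-5/2$. We may assume $\Delta>0$. Then both weights are positive, so $E$ is full and $G_i=G(c_i,u_i)$ satisfies $0<G_i\le L(c_i,u_i)$. Write
$$\Delta'=G_1+G_2-\frac52,\qquad e=u_1+u_2+d-g=u_1+u_2+2d-6.$$
By (4.1) and the Lipschitz property, $\Delta'\le H(c_1)-H(6-c_2)\le g$. From $G_i\le L(c_i,u_i)$ we get $\Delta'\le\frac23e$ and, by (4.3), $\Delta'\le d$. In particular $e>0$, because $\Delta'\ge\Delta>0$.

Suppose that $\mu=\mu(E)=u_2$. We claim that $\Delta\le\frac32\mu\Delta'$. This is clear if $\mu\ge2/3$. If $\mu<2/3$, then $G_1\le5/2$ gives
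$$\Delta\le\frac32\mu G_2+\Bigl(G_1-\frac52\Bigr)\le\frac32\mu\Delta'.$$
Also $\Delta\le\omega_2\le\frac94\mu$. Altogether,
$$\Delta\le\frac32\mu\cdot\min\Bigl\{\frac23e,\ g,\ d,\ \frac32\Bigr\}.\eqno (4.4)$$

If $e\le d/2$, then $2d-6<d/2$, so $d<4$ and $g>2$. By (4.4),
$$\Delta\le\mu e\le\frac23g\mu e=\frac23\rho(E).$$

If $e>d/2$, then $\frac23\rho(E)=\frac13\mu gd$. Since $g+d=6$, we have $gd\ge\frac92\min\{g,d\}$ when $\min\{g,d\}\le\frac32$, and $gd\ge\frac{27}4$ otherwise. In both cases (4.4) gives $\Delta\le\frac13\mu gd$. \hfill$\Box$

\medskip\noindent
{\bf Lemma 4.2.} {\it If $p\ge q\ge r>0$ and $p+q+r\le6$, then
$$\omega(p,r)+\omega(q,r)+\omega(r,q)\ge pqr-\frac54.\eqno (4.5)$$
Equality can hold only for $(p,q,r)=(2,2,2)$ and $(p,q,r)=(4,1,1)$.}

\medskip\noindent
{\bf Proof.} Write $k=q+r\le4$, $L_q=L(q,r)$ and $L_r=L(r,q)$. Directly from the definition and from (4.3),
$$L_r\le L_q\le 2q-\frac34,\qquad L_q\ge k-\frac34,\qquad L_q+L_r=2k-\frac32,\qquad L_r\le r+\frac54.\eqno (4.6)$$
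Since $H$ is $1$-Lipschitz and vanishes on $[\frac92,6]$, we have
$$H(6-k)\le\Bigl(k-\frac32\Bigr)^+\le L_q^+\le L(p,r)^+.\eqno (4.7)$$
Also $H(6-k)\le H(p)$. Hence $G(p,r)\ge H(6-k)\ge G(6-k,r)$. So if $p<6-k$, replacing $p$ by $6-k$ does not increase the left side of (4.5), and it strictly increases the right side. We may therefore assume that
$$p+q+r=6.$$
Then $p\ge2\ge r$, and $G(p,r)=H(p)$ by (4.7). We denote the three weights in (4.5) by $\omega_p$, $\omega_q$, $\omega_r$ and put
$$\Phi=\omega_p+\omega_q+\omega_r+\frac54-pqr.$$
Note that the term $\frac94q$ never gives the minimum in $\omega_r$, since $L_r^+<2q$.

\medskip\noindent
{\bf Case 1.} $r\le 2/3$. Here $L_r<5/2=H(r)$ by (4.6), so $G(r,q)=L_r^+$. From (4.2) we obtain $\omega_p+\omega_q+\omega_r\ge\frac32rM$, where
$$M=\min\Bigl\{H(p),\frac32\Bigr\}+\min\Bigl\{G(q,r),\frac32\Bigr\}+L_r.$$
If $L_q\le3/2$, then $q<2$ and $H(q)>3/2$, so $M\ge L_q+L_r$. If $L_q>3/2$, we use $\min\{H(c),\frac32\}\ge\min\{\frac{17}4-c,\frac32\}$ for $c=p$ and $c=q$. The first two terms of $M$ then have sum at least
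$$\min\Bigl\{3,\ \frac{23}4-p,\ \frac{23}4-q,\ \frac{17}2-p-q\Bigr\}\ge\min\Bigl\{q+r-\frac14,\ \frac52\Bigr\}.$$
Thus $M$ is at least one of the three numbers
$$2q+2r-\frac32,\qquad \frac53q+\frac73r-1,\qquad \frac23q+\frac43r+\frac74.$$
Accordingly, $pq-\frac32M$ is at most one of
$$\begin{array}{l}
q(3-r-q)-3r+\frac94\ \le\ \frac14r^2-\frac92r+\frac92,\\[4pt]
q(\frac72-r-q)-\frac72r+\frac32\ \le\ \frac14r^2-\frac{21}4r+\frac{73}{16},\\[4pt]
q(5-r-q)-2r-\frac{21}8\ \le\ \frac14r^2-\frac92r+\frac{29}8,
\end{array}$$
where we have maximized over $q$. Each of these is at most $\frac14r^2+\frac{14}3(1-r)$. Hence
$$\Phi\ge\frac54-\frac14r^3-\frac{14}3r(1-r)\ge\frac54-\frac2{27}-\frac76=\frac1{108}>0.$$

\medskip\noindent
{\bf Case 2.} $r\ge2/3$. Now $L_q\ge L_r>0$, and the middle term in (4.2) can be omitted. So
$$\omega_p=\min\Bigl\{H(p),\frac94r\Bigr\},\qquad \omega_q=\min\Bigl\{H(q),L_q,\frac94r\Bigr\},\qquad \omega_r=\min\{H(r),L_r\}.$$
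Put $y=(p-q)/2$ and $\psi(r)=r(6-r)^2/4$. Then
$$p=3-\frac r2+y,\qquad pqr=\psi(r)-ry^2,\qquad L_r=r+\frac54-\frac23y.\eqno (4.8)$$
Completing the square and using $r\ge2/3$, we get
$$ry^2-\frac23y\ge-\frac16,\qquad ry^2-\frac53y\ge-\frac{25}{24}.\eqno (4.9)$$
The following four subcases cover all possibilities.

\medskip\noindent
{\bf Subcase 2.1.} $\omega_r=H(r)$. Then $H(r)\le L_r\le r+\frac54$, which forces $r\ge5/4$ and so $\frac94r>\frac52$. Also $H(q)\le H(r)\le L_r\le L_q$. Hence $\omega_p=H(p)$ and $\omega_q=H(q)$. Write $p=2+\epsilon_1$, $q=2+\epsilon_2$, $r=2+\epsilon_3$. Then $\epsilon_1+\epsilon_2+\epsilon_3=0$, $0\le\epsilon_1<4$ and
$$pqr=8-(\epsilon_1^2+\epsilon_2^2+\epsilon_3^2)+\epsilon_1\epsilon_2\epsilon_3.$$
By (4.1),
$$H(p)+H(q)+H(r)+\frac54\ge8-\epsilon_2^2-\epsilon_3^2.$$
Since $\epsilon_2\epsilon_3\le\epsilon_1^2/4$, it follows that
$$\Phi\ge\epsilon_1^2-\epsilon_1\epsilon_2\epsilon_3\ge\epsilon_1^2\Bigl(1-\frac{\epsilon_1}4\Bigr)\ge0.$$
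Equality requires $\epsilon_1=0$, that is, $p=q=r=2$.

\medskip\noindent
{\bf Subcase 2.2.} {\it $\omega_r=L_r$ and $\omega_q=L_q$.} By (4.7) we have $H(p)\le L_q\le\frac94r$, so $\omega_p=H(6-k)$. Furthermore
$$pqr\le\frac14k^2(6-k)=3k-2-\frac14(k-2)^3,$$
with equality only if $q=r$. By (4.6),
$$\Phi\ge H(6-k)-\Bigl(k-\frac74\Bigr)+\frac14(k-2)^3.$$
The right side equals
$$\left\{\begin{array}{ll}
\frac14(k-2)^3&\mbox{if $2\le k\le4$,}\\[3pt]
(k-2)^2+\frac14(k-2)^3&\mbox{if $\frac32\le k\le2$,}\\[3pt]
\frac74-k+\frac14(k-2)^3&\mbox{if $\frac43\le k\le\frac32$.}
\end{array}\right.$$
The last expression is at least $\frac14-\frac2{27}$. Hence $\Phi\ge0$, and equality requires $k=2$ and $q=r$, that is, $(p,q,r)=(4,1,1)$.

\medskip\noindent
{\bf Subcase 2.3.} {\it $\omega_r=L_r$ and $\omega_q=H(q)$.} Then $H(p)\le H(q)\le\frac94r$, so $\omega_p=H(p)$. Moreover $q>8/5$, for otherwise
$$H(q)\ge2.49>2.45\ge2q-\frac34\ge L_q.$$
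So (4.1) gives $H(p)+H(q)\ge\frac52+r-\frac4{25}$. By (4.8) and (4.9),
$$\Phi\ge5+2r-\psi(r)-\frac16-\frac4{25}.$$
Since $r\le2$,
$$4\bigl(5+2r-\psi(r)\bigr)=(2-r)(r-1)^2+8r^2-23r+18\ge\frac{47}{32}.$$
Therefore $\Phi\ge\frac{47}{128}-\frac{49}{150}>0$.

\medskip\noindent
{\bf Subcase 2.4.} {\it $\omega_r=L_r$ and $\omega_q=\frac94r$.} We use
$$\psi(r)=\frac52+\frac{15}4r-\frac14(r-1)^2(10-r)\le\frac52+\frac{15}4r.$$
If $\omega_p=H(p)$, then $\omega_p\ge\frac{17}4-p=\frac54+\frac r2-y$, and (4.8) and (4.9) give
$$\Phi\ge\frac{15}4+\frac{15}4r-\psi(r)+ry^2-\frac53y\ge\frac54-\frac{25}{24}>0.$$
If $\omega_p=\frac94r$, they give
$$\Phi=\frac52+\frac{11}2r-\psi(r)+ry^2-\frac23y\ge\frac74r-\frac16>0.$$

\medskip
This completes the proof of Lemma 4.2. \hfill$\Box$

\medskip
We can now combine the estimates.

\medskip\noindent
{\bf Theorem 4.1.} {\it If an admissible set $X$ is a union of $N$ distinct cosets of a lattice $\Gamma$, then
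$$\det\Gamma\ge196N.$$
Equality holds only if $X$ is a translate of a lattice obtained from $\Lambda$ by changing the signs of some coordinates.}

\medskip\noindent
{\bf Proof.} At every vertex ${\bf v}$, the three weights have sum at least $\nu({\bf v})-5/4$. For an occupied vertex this is Lemma 4.2, and for an unoccupied vertex it holds trivially and strictly. Let $\Sigma$ be the sum of all weights modulo $\Gamma$. We sum first over the $8N$ vertices and then over the $12N$ edges. By Lemma 4.1 and Theorem 3.1,
$$\sum_{\bf v}\nu({\bf v})-10N\le\Sigma\le30N+\frac23\sum_E\rho(E)\le30N+2U.\eqno (4.10)$$
This is (2.4), and so $\det\Gamma\ge196N$ by Lemma 2.3.

Suppose that $\det\Gamma=196N$. Then equality holds at every vertex and on every edge. So every vertex is occupied, and by Lemma 4.2 its box is either a {\it block} of size $2\times2\times2$ or a {\it rod} of size $4\times1\times1$. Since $c_1+c_2\le6$, Example 4.1 and (2.5) leave the following possibilities for an edge:
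$$\begin{array}{c|ccccc}
(c_1,c_2)&(2,4)&(1,1)&(2,2)&(2,1)&(4,1)\\ \hline
\omega_1+\omega_2&5/2&5/2&9/2&7/2&3/2\\
\frac52+\frac23\rho(E)&5/2&5/2&47/6&11/2&5/2
\end{array}$$
Only the first two give equality. Thus the three neighbors of a vertex with a block carry rods that point toward it, and every rod points toward a block. The eight vertices of each cube therefore split into two groups, each consisting of a vertex with a block and its three neighbors. The two blocks lie at the ends of a main diagonal, which we call the {\it axis} of the cube.

Consider a cube with center ${\bf x}$. After changing the signs of coordinates, we may assume that its axis has direction $(1,1,1)$. The eight cubes that overlap it are then centered at
$${\bf x}\pm(4,4,4),\qquad {\bf x}\pm(5,5,-2),\qquad {\bf x}\pm(5,-2,5),\qquad {\bf x}\pm(-2,5,5).$$
Each of them also has its axis in direction $(1,1,1)$. Indeed, the cube at ${\bf x}+(4,4,4)$ has a block at its vertex with signs $(-,-,-)$. The cube at ${\bf x}+(5,5,-2)$ has a vertical rod at its vertex with signs $(-,-,+)$, and hence a block at $(-,-,-)$. The other six are symmetric.

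The four vectors displayed above are ${\bf a}_1+{\bf a}_2+{\bf a}_3$, ${\bf a}_1+{\bf a}_2$, ${\bf a}_1+{\bf a}_3$ and ${\bf a}_2+{\bf a}_3$, and they generate $\Lambda$. So the cubes that can be reached from the given one by successive overlaps are exactly those centered at ${\bf x}+\Lambda$. The same argument applies to every cube. Each class of cubes connected by overlaps thus accounts for a packing of $C$ of density $45/49$. Two classes would give a density greater than one, so there is only one class, and $X={\bf x}+\Lambda$. \hfill$\Box$

\medskip
Theorem 4.1 and Lemma 2.1 prove the Main Theorem.

\medskip\noindent
{\bf Remark 4.1.} {\it The estimate $(4.10)$ is an average over all cubes of the packing. It does not decide the stronger local conjectures on shadows and on Voronoi cells in \cite{zong14} and \cite{zong18}. The uniqueness statement has to be restricted, for example to periodic packings, since deleting finitely many bodies from a packing does not change its density.}

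\end{document}
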